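\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,upgreek,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{intro_definition}{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\trace}{trace}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Int}{Int}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Sp}{\mathbf{S}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\Hm}{\mathscr{H}}
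\newcommand{\vol}{\boldsymbol{\alpha}}
\newcommand{\cc}{\mathbf{c}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\without}{\mathbin{\sim}}

\title{Sharp Diameter Bounds for Indecomposable Varifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper determines the best constant in the bound for the diameter of a connected $m$ dimensional varifold by the integral of the $(m-1)$-th power of its mean curvature, for $m\le 4$ in every codimension and for every $m$ in codimension one. Thin cylinders are optimal exactly when $m\le4$; for $m\ge5$, the optimal hypersurfaces are sought among convex spindles. In arbitrary codimension, the constant is determined asymptotically as $m\to\infty$. A sharp bound for the mean width is proved in all dimensions and codimensions. For $m\ge3$, the results are new also for smooth submanifolds.
\end{abstract}

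\section*{Introduction}

\textbf{General hypothesis.}
Throughout the paper, $2\le m<n$ are integers, $k=m-1$, $0\ne V\in\mathbf V_m(\R^n)$, and $X=\spt\|V\|$ is compact. We suppose that $\|\updelta V\|$ is a Radon measure, absolutely continuous with respect to $\|V\|$, and that, with $h=\mathbf h(V,\cdot)$,
\begin{gather*}
\textstyle\int|h|^m\ud\|V\|<\infty,\qquad \boldsymbol\Theta^m(\|V\|,x)\ge1\ \text{ for $\|V\|$ almost all $x$},\\
\boldsymbol\Theta^{*m}(\|V\|,x)<\infty\ \text{ for all $x$}.
\end{gather*}
The last condition is automatic if $h\in\mathbf L_p(\|V\|,\R^n)$ for some $p>m$ (see \cite[17.7, 17.8]{Sim83}), or if $m=2$ and $V$ is integral (see \cite[Appendix A]{KS04}). Immersions of class $2$ of closed manifolds give such varifolds. Their mean curvature vector is the trace of the second fundamental form.

\medskip
\textbf{Motivation.}
Menne \cite{Men16} and Chou \cite{Cho22} showed that varifolds split into indecomposable pieces. A basic geometric property of such a piece is that its mean curvature controls its size. Topping \cite{Top08} bounded the geodesic diameter of a closed connected submanifold by a multiple of $\int|h|^{m-1}$, and Menne and Scharrer \cite{MS17} extended this bound to indecomposable varifolds. Their constants are not optimal.

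For surfaces in $\R^3$, Topping conjectured in \cite{Top98} that long thin cylinders give the best constant for the extrinsic diameter. He recently proved this for embedded surfaces, by way of a bound for the mean width \cite{Top26}, and Miura \cite{Miu26} extended the result to immersed surfaces. We address the same problem in higher dimensions and for varifolds. From dimension five on, the answer is different.

\medskip
\textbf{Description of results.}
All diameters in this paper are extrinsic.

\begin{intro_definition}
Let $Z(m)=(m-1)^{m-1}m\vol(m)$; this is the integral of $|h|^{m-1}$ over a round cylinder of unit length and any radius. Let $\Gamma(m)$ be the infimum of
\[
(\diam M)^{-1}\textstyle\int_M|\mathbf h(M,\cdot)|^{m-1}\ud\Hm^m
\]
over all smooth closed convex hypersurfaces of revolution $M$ in $\R^{m+1}$.
\end{intro_definition}

\begin{theoremA}[see Theorem \ref{thm:main}]
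Suppose $X$ is connected, as is the case if $V$ is indecomposable. If $m\le4$ or $n=m+1$, then
\[
\Gamma(m)\diam X\le\textstyle\int|h|^{m-1}\ud\|V\|.
\]
For all $m$ and $n$, this holds with $(1-\varepsilon_m)\Gamma(m)$ in place of $\Gamma(m)$, where $\varepsilon_m$ depends only on $m$ and tends to $0$ as $m\to\infty$. Moreover, $\Gamma(m)=Z(m)$ if and only if $m\le4$, so that
\[
\Gamma(2)=2\pi,\qquad\Gamma(3)=16\pi,\qquad\Gamma(4)=54\pi^2,
\]
and $\Gamma(m)/Z(m)$ is asymptotic to $\mathrm e\sqrt{\pi\log m}/m$.
\end{theoremA}

By its definition, $\Gamma(m)$ cannot be improved. For $m\ge5$, it is the threshold value of a parameter in a first order ordinary differential equation (see \ref{rem:threshold}). The exact constant for $m\ge5$ and $n\ge m+2$ is not determined here.

Let $\mathbf w(X)$ be the mean width of $X$, normalized so that the mean width of a segment is its length.

\begin{theoremB}[see Theorem \ref{thm:width}]
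Suppose $X$ is connected. Then
\[
m^{m-1}\vol(m)\,\mathbf w(X)\le\textstyle\int|h|^{m-1}\ud\|V\|,
\]
and equality holds for round spheres.
\end{theoremB}

Applied to the integral decompositions of \cite{Cho22}, both theorems bound the sum of the sizes of all components, counted with multiplicity (see \ref{cor:decomposition}).

The proofs use a function $\Phi$ which exceeds the support function by the total persistence, in the sense of \cite{CEHM10}, of the connected components of sublevel sets. The singular part of its Hessian is negative semidefinite, and the remaining part involves only critical points of index at most one. We test this matrix inequality with anisotropic fields, which are found from the problem for hypersurfaces of revolution. Related functions on the sphere of directions, a signed support function and a component function, appear in the work of Li and Li on Minkowski's inequality \cite{LL26a,LL26b}; we claim no priority for the use of such a function.

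\medskip
\textbf{Organization of this paper.}
Section \ref{sec:notation} fixes the notation, and Section \ref{sec:cofactors} contains the linear algebra. In Section \ref{sec:components}, we prove the Hessian inequality and deduce an estimate for arbitrary compact connected sets. In Section \ref{sec:projection}, the terms of that estimate are bounded by the mean curvature. Section \ref{sec:fields} introduces test fields and proves Theorem B. Section \ref{sec:revolution} treats hypersurfaces of revolution, and Section \ref{sec:diameter} proves Theorem A.

\section{Notation}\label{sec:notation}

\paragraph{Symbols and terminology.}
We follow \cite{Fed69} and \cite{All72}. In particular, $\vol(m)$ is the volume of the unit ball of $\R^m$, $\mathbf U(a,r)$ and $\B(a,r)$ are open and closed balls, $\bullet$ is the inner product, and $T_\natural$ is the orthogonal projection onto $T$. We write $\Sp$ for the unit sphere of $\R^n$, $\gamma_j$ for the standard Gaussian density on $\R^j$, and $t^\pm=\max\{\pm t,0\}$. Integrals over subspaces and spheres refer to the Hausdorff measure of the corresponding dimension. Smooth means of class $\infty$, and homogeneous means positively homogeneous.

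Hessians are regarded as symmetric endomorphisms. For such endomorphisms, $Q\bullet K=\trace(QK)$, $\cof K$ is the cofactor matrix, and $Q_T=T_\natural\circ Q|T$. For a field $A$ of them, $\Div^2A=\sum_{i,j}\partial_i\partial_jA_{ij}$. For nonempty compact $Y\subset\R^n$, we let
\[
H_Y(g)=\sup\{g\bullet y:y\in Y\},\qquad \mathbf w(Y)=\sqrt{2\pi}\textstyle\int H_Y\gamma_n\ud\mathscr L^n .
\]
Then $\mathbf w(Y)$ is the first intrinsic volume of the convex hull of $Y$, and $\diam Y\le\mathbf w(Y)$.

\paragraph{Facts on varifolds.}
The norm of $\mathbf L_p(\|V\|\llcorner E)$ is denoted by $\|\cdot\|_{p;E}$, and $m'=m/(m-1)$. By \cite[5.5(1)]{All72}, $V$ is rectifiable. By \cite[18.6]{Sim83}, there is a number $\Delta$, depending only on $m$, such that
\begin{equation}\label{eq:sobolev}
\|f\|_{m';\R^n}\le\Delta\Big(\textstyle\int|S_\natural\nabla f(x)|\ud V(x,S)+\int f|h|\ud\|V\|\Big)
\end{equation}
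for nonnegative $f$ of class $1$ with compact support.

\section{Cofactors}\label{sec:cofactors}

\begin{definition}
Suppose $Q\ge0$ and $K$ are symmetric endomorphisms of a Euclidean space of dimension $j\ge2$. Let $F(Q,K)=(Q\bullet\cof K)^+$ if $K$ has at most one negative eigenvalue, and $F(Q,K)=0$ otherwise. Let $G(K)=\det K$ if $K\ge0$, and $G(K)=0$ otherwise. In case $j=m$, let
\[
\cc(Q)=\sup\{F(Q,K):\trace K\le1\}.
\]
\end{definition}

\begin{remark}\label{rem:F}
In an eigenbasis of $K$ with eigenvalues $\lambda_1\le\dots\le\lambda_j$, we have $Q\bullet\cof K=\sum_iQ_{ii}\prod_{l\ne i}\lambda_l$. This is nonpositive if $\lambda_2=0$. Hence $F$ is continuous, and so is $G$. If $\lambda_j\le2$, then $F(Q,K)\le2^{j-1}\trace Q$ and $G(K)\le2^j$.

The function $\cc$ is a supremum of linear functions. If $j=m$ and $\trace K\le t$, then $G(K)\le(t^+)^m$, and, by homogeneity, $F(Q,K)\le\cc(Q)(t^+)^k$ provided $\cc(Q)<\infty$.
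\end{remark}

\begin{lemma}\label{lem:garding}
Suppose $m\ge3$ and $Q$ has the $m$ eigenvalues $a,b,\dots,b$, where $0\le a<k^2b$. Then
\[
\cc(Q)\le b\Big(\frac{(k-1)b}{k^2b-a}\Big)^{k-1}.
\]
For every $m\ge2$, the identity map satisfies $\cc(\mathbf 1)\le m^{2-m}$.
\end{lemma}
\begin{proof}
The case $m=2$ of the last assertion is clear, and its other cases follow from the first assertion. By continuity of $F$, we may assume $a>0$.

Let $p(K)=\trace\cof K$, and let $\mathcal C$ be the cone of those $K$ with $p(K+t\mathbf 1)>0$ for all $t\ge0$. G\aa rding's inequality \cite{Gar59} states that
\[
k^{-1}\nabla p(K_0)\bullet K_1\ge p(K_0)^{1-1/k}p(K_1)^{1/k}\quad\text{for $K_0,K_1\in\mathcal C$}.
\]
If $K$ has at most one negative eigenvalue and $p(K)>0$, then $K\in\mathcal C$. Indeed, $\lambda_2>0$ by \ref{rem:F}, and both factors of
\[
p(K+t\mathbf 1)=\prod_{i\ge2}(\lambda_i+t)\cdot\Big(1+\sum_{i\ge2}\frac{\lambda_1+t}{\lambda_i+t}\Big)
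\]
are nondecreasing in $t\ge0$.

Suppose $F(Q,K)>0$ and let $K_1=Q^{-1/2}KQ^{-1/2}$. Then $F(Q,K)=ab^kp(K_1)$, $K_1\in\mathcal C$, and $\trace K=Q\bullet K_1$. In an eigenbasis of $Q$, let $K_0$ be diagonal with entries $y,1,\dots,1$, where $1+(k-1)y=kb/a$. Then
\[
\nabla p(K_0)=\frac ka\,Q,\qquad p(K_0)=1+ky=\frac{k^2b-a}{(k-1)a}>0 .
\]
Thus $K_0\in\mathcal C$, and G\aa rding's inequality gives the conclusion.
\end{proof}

\section{Components of sublevel sets}\label{sec:components}

No varifold occurs in this section. We first work with polynomials and then pass to the distance function of a compact connected set.

\begin{definition}\label{def:tame}
Suppose $R>0$. A smooth function $\phi:\R^n\to\R$ is called \emph{$R$ tame} if $\phi(x)/|x|\to\infty$ as $|x|\to\infty$ and there is a closed ball $D$ with the following two properties.
\begin{enumerate}
\item $|\nabla\phi|>R$ on $\R^n\without\Int D$.
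\item On $D$, $\phi$ agrees with a polynomial whose gradient attains each value at most $J$ times, for some $J<\infty$.
\end{enumerate}
For $|g|<R$, let $u_g(x)=\phi(x)-g\bullet x$, let $N(g,l)$ be the number of connected components of $\{u_g<l\}$, and define
\[
\phi^*(g)=-\min u_g,\qquad \Phi(g)=\phi^*(g)+\textstyle\int(N(g,l)-1)^+\ud l .
\]
\end{definition}

\begin{remark}\label{rem:isotopy}
We use the following standard consequence of the isotopy lemma. If $v_t$ is a smooth family of functions, parametrized by a compact interval, the set $\{(t,x):v_t(x)\le0\}$ is compact, and $0$ is a regular value of each $v_t$, then the sets $\{v_t<0\}$ are mutually diffeomorphic.

Each component of $\{u_g<l\}$ contains a local minimum of $u_g$, and all critical points of $u_g$ lie in $\Int D$. Hence $N\le J$, and $N(g,l)=1$ if $l>\max_Du_g$. Moreover, $N$ is constant near $(g,l)$ whenever $l$ is a regular value of $u_g$. Denoting by $\chi$ the characteristic function of $\{l:l>0\}$, we have
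\begin{equation}\label{eq:Phi}
\Phi(g)=\textstyle\int(N(g,l)-\chi(l))\ud l .
\end{equation}
Therefore $\Phi$ is continuous, by dominated convergence.
\end{remark}

The next lemma shows that $\Phi$, unlike $\phi^*$, has no convex corners.

\begin{lemma}\label{lem:corner}
Suppose $\phi$ is $R$ tame, $|g|<R$, and $v\in\R^n$. Then
\[
\limsup_{t\to0+}t^{-1}\big(\Phi(g+tv)+\Phi(g-tv)-2\Phi(g)\big)\le0 .
\]
\end{lemma}
\begin{proof}
Let $u=u_g$. For a critical value $c$ of $u$, let $Y_c$ be the finite set of critical points with that value. The inequality of \L ojasiewicz (see \cite[6.8]{BM88}) states that $|u(x)-c|^\vartheta\le C|\nabla u(x)|$ near $Y_c$, for some $0<\vartheta<1$ and $C<\infty$. Consequently, as $t\to0+$,
\begin{equation}\label{eq:loj}
\parbox{0.8\textwidth}{each point $x$ with $|\nabla u(x)|=O(t)$ is at distance $o(1)$ from some $Y_c$ and satisfies $u(x)=c+o(t)$.}
\end{equation}

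Fix $c$. Suppose $w$ is smooth, has bounded gradient, and has no zero in $Y_c$. We claim that, for small $t>0$, the number of components of $\{u<c+tw\}$ is a number $\beta_c(I)$ depending only on $I=Y_c\cap\{w>0\}$. To see this, let $w$ range over the segment joining two such functions with the same $I$. A critical point $x$ of $u-tw$ with value $c$ would satisfy $|\nabla u(x)|=O(t)$ and $u(x)-c=tw(x)$. For small $t$, this contradicts \eqref{eq:loj}, since $|w|$ is bounded away from $0$ near $Y_c$. The claim follows from \ref{rem:isotopy}.

For $y\in Y_c$, choose smooth functions $\zeta_y\ge0$ with disjoint compact supports and $\zeta_y(y)=1$. The open sets
\[
E_I=\Big\{u<c+t\Big(2\sum_{y\in I}\zeta_y-1\Big)\Big\}
\]
satisfy $E_I\cup E_{I'}=E_{I\cup I'}$ and $E_I\cap E_{I'}=E_{I\cap I'}$. The Mayer--Vietoris sequence in degree zero therefore yields
\begin{equation}\label{eq:MV}
\beta_c(I)+\beta_c(Y_c\without I)\le\beta_c(Y_c)+\beta_c(\varnothing).
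\end{equation}

Choose $L>\max\{|v\bullet x|:x\in D\}$. By \eqref{eq:loj}, for small $t$ and $|s|\le t$, each critical value of $u_{g+sv}$ is at distance less than $Lt$ from a critical value of $u$. Thus, by \ref{rem:isotopy} and \eqref{eq:Phi}, the quotient in the statement equals
\[
\sum_c\int_{-L}^L\big[N(g+tv,c+t\tau)+N(g-tv,c-t\tau)-N(g,c+t\tau)-N(g,c-t\tau)\big]\ud\tau .
\]
The four terms correspond to the functions $w(x)=v\bullet x+\tau$, $-v\bullet x-\tau$, $\tau$, and $-\tau$. For all but finitely many $\tau$, the integrand hence tends to a nonpositive number by \eqref{eq:MV}. It is bounded by $2J$, and the lemma follows.
\end{proof}

\begin{theorem}\label{thm:hessian}
Suppose $\phi$ is $R$ tame and $A$ is a smooth field of positive semidefinite endomorphisms with compact support in $\mathbf U(0,R)$. Then
\[
\textstyle\int\Phi\Div^2A\ud\mathscr L^n\le\int F(A\circ\nabla\phi,D^2\phi)\ud\mathscr L^n .
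\]
\end{theorem}
\begin{proof}
Let $\Omega$ consist of those $g\in\mathbf U(0,R)$ for which the critical points of $u_g$ are nondegenerate and have distinct values. This set is open, and it is semialgebraic by the Tarski--Seidenberg theorem. Near a regular value of $\nabla\phi$, the critical points $x_i(g)$ and their values $c_i(g)$ are smooth functions, with
\[
\nabla c_i=-x_i,\qquad D^2c_i=-(D^2\phi(x_i))^{-1}.
\]
Since $\nabla(c_i-c_j)\ne0$ for $i\ne j$, Sard's theorem shows that $\Omega$ has full measure in $\mathbf U(0,R)$.

On $\Omega$, \eqref{eq:Phi} gives $\Phi=\sum_i\epsilon_ic_i$, where $\epsilon_i=N(g,c_i-)-N(g,c_i+)$ is locally constant. By Morse theory, $\epsilon_i=-1$ if $x_i$ has index $0$, $\epsilon_i\in\{0,1\}$ if it has index $1$, and $\epsilon_i=0$ otherwise. Hence
\[
D^2\Phi(g)=\sum_{\epsilon_i\ne0}\frac{\cof D^2\phi(x_i)}{|\det D^2\phi(x_i)|}\quad\text{for $g\in\Omega$}.
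\]
By the area formula for $\nabla\phi|D$, this function is summable over $\Omega$ and
\[
\textstyle\int_\Omega A\bullet D^2\Phi\ud\mathscr L^n\le\int F(A\circ\nabla\phi,D^2\phi)\ud\mathscr L^n .
\]

Fix $v\ne0$. Almost every line parallel to $v$ meets $\mathbf U(0,R)\without\Omega$ in a semialgebraic null set, hence in a finite set, and $D^2\Phi$ is summable along it. On such a line, $\Phi$ is continuous and has one-sided derivatives at the exceptional points, and the jumps of its derivative are nonpositive by \ref{lem:corner}. Let $\mathcal N$ be the summable function $D^2\Phi$ minus the distributional Hessian of $\Phi$. By Fubini's theorem, $\mathcal N\bullet(v\otimes v)\ge0$ for every $v$. Thus the mollifications of $\mathcal N$ are positive semidefinite, and $\mathcal N(A)\ge0$.
\end{proof}

\begin{remark}\label{rem:distance}
Suppose $Y\subset\R^n$ is nonempty and compact, $\phi=\frac12\dist(\cdot,Y)^2$, and $\xi:\R^n\to Y$ is a Borel selection of nearest points. The function
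\[
\tfrac12|z|^2-\phi(z)=\sup\{z\bullet y-\tfrac12|y|^2:y\in Y\}
\]
is convex and has $\xi(z)$ as a subgradient at $z$. By Alexandrov's theorem (see \cite[14.25]{Vil09}), almost every $z$ is \emph{regular} in the following sense: $\phi$ has a second order Taylor expansion at $z$, $\xi$ is differentiable at $z$, and
\[
\nabla\phi(z)=z-\xi(z),\qquad D\xi(z)=\mathbf 1-D^2\phi(z)\ge0 .
\]
The first and second derivatives of the mollifications of $\phi$ converge almost everywhere to $\nabla\phi$ and $D^2\phi$. Finally,
\begin{equation}\label{eq:square}
\phi(x)-g\bullet x=\min\{\tfrac12|x-y-g|^2-g\bullet y:y\in Y\}-\tfrac12|g|^2,
\end{equation}
so that $\phi^*(g)=H_Y(g)+\frac12|g|^2$.
\end{remark}

\begin{theorem}\label{thm:sets}
Suppose $Y$ and $\phi$ are as in \ref{rem:distance}, $Y$ is connected, $A$ is a smooth field of positive semidefinite endomorphisms with compact support, and $f=\Div^2A$. Then
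\begin{multline*}
\textstyle\int(H_Y(g)+\tfrac12|g|^2)f(g)\ud g\le\int F(A\circ\nabla\phi,D^2\phi)\ud\mathscr L^n\\
+\diam Y\textstyle\int|\nabla\phi|\,(f^-\circ\nabla\phi)\,G(D^2\phi)\ud\mathscr L^n .
\end{multline*}
\end{theorem}
\begin{proof}
Choose $R$ and $\rho$ with $\spt A\subset\mathbf U(0,R)$ and $Y\subset\B(0,\rho)$, and let $D=\B(0,R+\rho+2)$. Mollify $\phi$ and approximate the result, with two derivatives on $2D$, by a polynomial. Add $\delta\sum_ix_i^{2q}$, where $2q$ exceeds the degree and $\delta>0$ is small. The gradient of the new polynomial attains each value at most $(2q-1)^n$ times, by B\'ezout's theorem. Glue this polynomial to the mollified function by a fixed cutoff which equals $1$ on $D$ and has support in $2D$. In this way we obtain $R$ tame functions $\phi_j$ with
\[
D^2\phi_j\le2\cdot\mathbf 1,\qquad|\nabla\phi_j(x)-x|\le\rho+1,\qquad\varepsilon_j=\max_D|\phi_j-\phi|\to0,
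\]
whose first and second derivatives converge almost everywhere to those of $\phi$. Let $\Phi_j$ be associated with $\phi_j$.

Fix $|g|<R$, and let $u(x)=\phi(x)-g\bullet x$ and $u_j(x)=\phi_j(x)-g\bullet x$. By \eqref{eq:square}, $u\le\min u+|g|\diam Y$ on the connected set $Y+g\subset D$, and each $x\in D$ is joined to $Y+g$ by a segment on which $u\le u(x)$. Let $x_0$ minimize $u_j$, and put $\eta=|g|\diam Y+2\varepsilon_j$. It follows that each $x\in D$ is joined to $x_0$ by a connected set on which $u_j\le u_j(x)+\eta$. Hence each component of $\{u_j<l\}$ not containing $x_0$ contains a local minimum $x$ with $l-\eta\le u_j(x)<l$. Integration in $l$ gives
\[
0\le\Phi_j(g)-\phi_j^*(g)\le(|g|\diam Y+2\varepsilon_j)\cdot(\text{number of local minima of $u_j$}).
\]
From \ref{thm:hessian} and the area formula, we infer
\begin{multline*}
\textstyle\int\phi_j^*f\ud\mathscr L^n\le\int F(A\circ\nabla\phi_j,D^2\phi_j)\ud\mathscr L^n\\
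+\textstyle\int(|\nabla\phi_j|\diam Y+2\varepsilon_j)(f^-\circ\nabla\phi_j)G(D^2\phi_j)\ud\mathscr L^n .
\end{multline*}
The integrands on the right vanish outside $D$ and are uniformly bounded by \ref{rem:F}. Moreover, $|\phi_j^*-\phi^*|\le\varepsilon_j$ on $\mathbf U(0,R)$. We let $j\to\infty$.
\end{proof}

\section{Nearest point projection}\label{sec:projection}

From now on, $\phi$ and $\xi$ are those of \ref{rem:distance} with $Y=X$. The use of the normal bundle of a varifold goes back to Almgren \cite{Alm86}. Results close to those of this section were obtained for integral varifolds by Santilli \cite{San20} and Menne \cite{Men23}. We give direct proofs under the general hypothesis, starting with a level set estimate in the manner of De Giorgi and Stampacchia.

\begin{lemma}\label{lem:max}
Suppose $a\in X$, $r,s>0$, $\Delta\|h\|_{m;\B(a,r)}\le\frac12$, $q$ is smooth, $q(a)=0$, and
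\[
q(x)\ge sr^{-2}|x-a|^2\quad\text{for $x\in X\cap\B(a,r)$}.
\]
Suppose $f\ge0$ is a Borel function with $\Lambda=\|f\|_{m;\B(a,r)}<\infty$ and
\[
D^2q(x)\bullet S_\natural+h(x)\bullet\nabla q(x)\le f(x)
\]
for $\|V\|$ almost all $x\in\B(a,r)$ and all $S\in\mathbf G(n,m)$. Let $E=\B(a,r)\cap\{q<s\}$ and $\mu=\|V\|(E)$. Then, with $C$ depending only on $m$,
\[
s^m\le C\Lambda^m\mu,\qquad\textstyle\int_{E\times\mathbf G(n,m)}|S_\natural\nabla q(x)|^2\ud V(x,S)\le s\Lambda\mu^{1-1/m}.
\]
\end{lemma}
\begin{proof}
For $0<t<s$, let $E_t=\B(a,r)\cap\{q<t\}$ and $\mu(t)=\|V\|(E_t)$. Let $w=t-q$ on $E_t$ and $w=0$ elsewhere. The closure of $X\cap E_t$ lies in $\mathbf U(a,r)$. After smoothing the positive part, we may therefore use $w\nabla q$ in the first variation and $w$ in \eqref{eq:sobolev}. The former gives
\[
\textstyle\int_{E_t\times\mathbf G(n,m)}|S_\natural\nabla q|^2\ud V\le\int wf\ud\|V\|\le\Lambda\|w\|_{m';E_t}.
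\]
Since $w\le t$ on $X$, the second conclusion follows as $t\to s$. In \eqref{eq:sobolev}, the term with $h$ can be absorbed, so that
\[
\|w\|_{m';E_t}\le2\Delta\,\mu(t)^{1/2}(\Lambda\|w\|_{m';E_t})^{1/2}.
\]
Hence $I(t)=\int w\ud\|V\|=\int_0^t\mu(\tau)\ud\tau$ satisfies $I(t)\le4\Delta^2\Lambda\mu(t)^{1+1/m}$. As $a\in X$, we have $I(t)>0$. Integrating this differential inequality, we find
\[
s\mu\ge I(s)\ge(s/(m+1))^{m+1}(4\Delta^2\Lambda)^{-m}.\qedhere
\]
\end{proof}

\begin{remark}\label{rem:lower}
The smallness condition on $h$ holds for all $a\in X$ once $r$ is small. Taking $q(x)=|x-a|^2$, $s=r^2$, and $f=2m+2r|h|$, we get $r^{2m}\le C\mu(\mu+r^m)$. Thus $\|V\|\B(a,r)\ge cr^m$ for $a\in X$ and small $r$, where $c>0$ depends only on $m$.
\end{remark}

\begin{lemma}\label{lem:lusin}
The measure defined for Borel sets $E$ by
\[
\psi(E)=\mathscr L^n\{z:\dist(z,X)\le1,\ \xi(z)\in E\}
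\]
is absolutely continuous with respect to $\|V\|$.
\end{lemma}
\begin{proof}
Since the upper density is finite everywhere, it suffices to prove $\psi(K)=0$ for compact $K\subset X$ such that $\|V\|(K)=0$ and, for some $M<\infty$, $\|V\|\B(a,r)\le Mr^m$ whenever $a\in K$ and $0<r\le1/M$. The positive constants $c$ and $C$ below depend only on $m$, $n$, and $M$.

Let $a\in K$, let $r$ be small, and let $\eta=r+\|h\|_{m;\B(a,2r)}\le1$. Suppose $\dist(z,X)\le1$ and $x=\xi(z)\in\B(a,r)$. We apply \ref{lem:max} on $\B(x,r)$ with
\[
q(y)=\tfrac12(|y-z|^2-|x-z|^2)+\eta r^{-1}|y-x|^2,\qquad s=\eta r,\qquad f=3m\eta r^{-1}+4|h| .
\]
Here $\Lambda\le C\eta$. Thus $\mu\ge cr^m$, and the mean value of $|S_\natural\nabla q|^2$ over $E\times\mathbf G(n,m)$ is at most $C\eta^2$. Since $|\nabla q-(a-z)|\le4\eta$ on $\B(x,r)$, Chebyshev's inequality gives
\[
V\{(y,S):y\in\B(a,2r),\ |S_\natural(z-a)|\le C\eta\}\ge cr^m .
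\]
For fixed $S$, the points $z\in\B(a,2)$ with $|S_\natural(z-a)|\le C\eta$ form a set of measure at most $C\eta^m$. Integrating in $z$ and using Fubini's theorem, we obtain $r^m\psi\,\B(a,r)\le C\eta^m\|V\|\B(a,2r)$. By \ref{rem:lower},
\[
\psi\,\B(a,r)\le C\eta^m\le C\textstyle\int_{\B(a,2r)}(1+|h|^m)\ud\|V\| .
\]
We sum over a maximal $r$ separated subset of $K$ and let $r\to0$.
\end{proof}

\begin{lemma}\label{lem:trace}
Suppose $z$ is regular, $x=\xi(z)$, $g=z-x$, $P=D\xi(z)$, and
\begin{equation}\label{eq:lebesgue}
\|h-h(x)\|_{m;\B(x,r)}=o(r)\quad\text{as $r\to0+$}.
\end{equation}
Then $T=\im P$ has dimension at least $m$. If $\dim T=m$, then $K=(P_T)^{-1}-\mathbf 1_T$ satisfies $\trace K\le-h(x)\bullet g$.
\end{lemma}
\begin{proof}
Let $\varepsilon>0$, $K_\varepsilon=(P+\varepsilon\mathbf 1)^{-1}-\mathbf 1$, and
\[
q(x+v)=-g\bullet v-\tfrac12K_\varepsilon v\bullet v .
\]
For $x+v\in X$ and $w=(P+\varepsilon\mathbf 1)^{-1}v$, we have $\phi(z+w)\le\frac12|g+w-v|^2$. Inserting the Taylor expansion of $\phi$ and $Pw=v-\varepsilon w$, this becomes
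\[
q(x+v)\ge\tfrac12\varepsilon|w|^2-o(|w|^2).
\]
Hence $q(y)\ge c|y-x|^2$ for some $c>0$ and all $y\in X$ near $x$.

Let $\Sigma_\varepsilon$ be the sum of the $m$ smallest eigenvalues of $K_\varepsilon$, and suppose $\Sigma_\varepsilon>-h(x)\bullet g$. Then $D^2q\bullet S_\natural+h(x)\bullet\nabla q\le0$ near $x$ for all $S$. For small $r$, \ref{lem:max} applies with $s=cr^2$ and $f=(|g|+1)|h-h(x)|$. It gives $r^{2m}\le o(r^m)\|V\|\B(x,r)$, contrary to the finiteness of the upper density. So $\Sigma_\varepsilon\le-h(x)\bullet g$. Both conclusions follow as $\varepsilon\to0$.
\end{proof}

\begin{theorem}\label{thm:bundle}
Suppose $f\ge0$ is a Borel function and $A$ is a continuous field of positive semidefinite endomorphisms, both vanishing outside $\B(0,1)$. Suppose that, for each $T\in\mathbf G(n,m)$, $\cc(A(g)_T)<\infty$ for almost all $g\in T^\perp$. Then
\begin{align*}
\textstyle\int(f\circ\nabla\phi)G(D^2\phi)\ud\mathscr L^n&\le\textstyle\int\!\int_{T^\perp}f(g)|g|^m|h(x)|^m\ud g\ud V(x,T),\\
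\textstyle\int F(A\circ\nabla\phi,D^2\phi)\ud\mathscr L^n&\le\textstyle\int\!\int_{T^\perp}\cc(A(g)_T)\big((h(x)\bullet g)^-\big)^k\ud g\ud V(x,T)\\
&\quad+\textstyle\int\!\int_{T^\perp}\trace A(g)\,|g|^m|h(x)|^m\ud g\ud V(x,T).
\end{align*}
\end{theorem}
\begin{proof}
There are disjoint Borel subsets $E_i$ of $m$ dimensional submanifolds $M_i$ of class $1$ which cover $\|V\|$ almost all of $X$ and at whose points the density is at least $1$, the tangent planes of $V$ and $M_i$ agree, and \eqref{eq:lebesgue} holds. By \ref{lem:lusin}, almost every $z$ with $\dist(z,X)\le1$ is regular and is a density point of some set $\xi^{-1}[E_i]$ containing it.

Consider such a point $z$, with the notation of \ref{lem:trace}. Since $z$ is a density point, $\im P$ lies in the tangent plane of $M_i$ at $x$. By \ref{lem:trace}, it equals that plane. As $\xi$ is constant on the segment from $x$ to $z$, we have $Pg=0$, that is, $g\in T^\perp$.

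Let $J=\det P_T$ be the $m$ dimensional Jacobian of $\xi$ at $z$. The Hessian $D^2\phi(z)$ equals $KP_T$ on $T$ and the identity on $T^\perp$. Since $K$ commutes with $P_T>0$, it has as many negative eigenvalues as $D^2\phi(z)$, and $\det D^2\phi(z)=J\det K$. If $K$ is invertible, then $(D^2\phi(z))^{-1}=K^{-1}T_\natural+\mathbf 1$. Hence, in general by continuity,
\[
Q\bullet\cof D^2\phi(z)=J\,(Q_T\bullet\cof K+\trace Q\,\det K).
\]
If $K$ has at most one negative eigenvalue, then $\det K\le G(K)$. Therefore
\[
G(D^2\phi(z))=J\,G(K),\qquad F(Q,D^2\phi(z))\le J\big(F(Q_T,K)+\trace Q\,G(K)\big).
\]
We estimate $F(Q_T,K)$ and $G(K)$ by \ref{rem:F} and \ref{lem:trace}. The regular points form a countable union of sets on which $\xi$ is Lipschitzian (see \cite[3.1.8]{Fed69}), so the coarea formula \cite[3.2.22]{Fed69} applies. It gives the conclusion, because the points considered in the fibre over $x$ lie in $x+T^\perp$ and $\Hm^m\llcorner\bigcup_iE_i\le\|V\|$.
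\end{proof}

\section{Test fields}\label{sec:fields}

\begin{definition}\label{def:field}
Suppose $A$ is a Borel field of positive semidefinite endomorphisms on $\R^n$, $\nu$ is a Radon measure over $\R^n$, and $\int|A(g)||g|^{-1}\ud g+\int|g|\ud\nu\,g<\infty$. We call $A$ a \emph{test field with measure $\nu$ and cost $M$}, where $M<\infty$, if the following two conditions hold.
\begin{enumerate}
\item\label{it:identity} $\int A\bullet D^2f\ud\mathscr L^n=\int f\ud\nu$ whenever $f$ is homogeneous of degree $1$ and smooth on $\R^n\without\{0\}$.
\item\label{it:cost} $\int_{T^\perp}\cc(A(g)_T)((w\bullet g)^+)^k\ud g\le M|w|^k$ whenever $T\in\mathbf G(n,m)$ and $w\in\R^n$.
\end{enumerate}
\end{definition}

The following theorem reduces our inequalities to the construction of test fields.

\begin{theorem}\label{thm:test}
Suppose $X$ is connected and $A$ is a test field with measure $\nu$ and cost $M$. Then
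\[
\textstyle\int H_X\ud\nu\le M\int|h|^k\ud\|V\| .
\]
\end{theorem}
\begin{proof}
Let $\eta$ be a smooth probability density on $\mathbf O(n)$ with respect to Haar measure. For $g\ne0$, define
\[
\tilde A(g)=\int_{\mathbf O(n)}\int_0^\infty O^{-1}A(rOg)O\;r^{n-2}\ud r\;\eta(O)\ud O .
\]
This field is smooth, positive semidefinite, and homogeneous of degree $1-n$. Let $\tilde f=\Div^2\tilde A$. For $f$ as in \ref{def:field}\eqref{it:identity}, the function $\tilde A\bullet D^2f-f\tilde f$ is the divergence of a vector field homogeneous of degree $1-n$, so its integral over $\Sp$ vanishes. Polar coordinates now give
\begin{equation}\label{eq:sphere}
\textstyle\int_\Sp f\tilde f=\int_\Sp\tilde A\bullet D^2f=\int\!\int f(O^{-1}g)\ud\nu\,g\;\eta(O)\ud O .
\end{equation}
Hence $\tilde f\ge0$, and the outer terms of \eqref{eq:sphere} agree also for $f=H_X$. Since $\cc$ is a supremum of linear functions and $k+(n-m-1)=n-2$, \ref{def:field}\eqref{it:cost} implies
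\begin{equation}\label{eq:cost}
\textstyle\int_{\Sp\cap T^\perp}\cc(\tilde A(g)_T)((w\bullet g)^+)^k\ud g\le M|w|^k\quad\text{for all $T$ and $w$}.
\end{equation}
In particular, $\cc(\tilde A(g)_T)<\infty$ for almost all $g\in T^\perp$.

Fix a smooth function $\zeta:\R\to[0,1]$ which equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. For $L>2$, let
\[
A_L(g)=\zeta(-\log|g|)\,\zeta(L+\log|g|)\,\tilde A(g),\qquad f_L=\Div^2A_L .
\]
Then $f_L=\tilde f\ge0$ where $1-L\le\log|g|\le-1$. On the two remaining shells of the support, $|f_L(g)|\le C|g|^{-1-n}$ with $C$ independent of $L$. We apply \ref{thm:sets} to $A_L$. As $L\to\infty$, its left side is $L\int_\Sp H_X\tilde f+O(1)$.

Its right side is estimated by \ref{thm:bundle}. The term containing $\diam X$ is $O(1)$, since the integral of $|g|^{m-n}$ over the part of the two shells in $T^\perp$ does not depend on $L$. The term containing $\trace A_L$ is $O(1)$, since $|g|^{m+1-n}$ is summable over $T^\perp\cap\B(0,1)$. By \eqref{eq:cost}, the remaining term is at most $LM\int|h|^k\ud\|V\|$. Dividing by $L$, we obtain
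\[
\textstyle\int_\Sp H_X\tilde f\le M\int|h|^k\ud\|V\| .
\]
Finally, we use \eqref{eq:sphere} and let $\eta$ concentrate at the identity.
\end{proof}

\begin{remark}\label{rem:gauss}
Let $M_0=(\sqrt{2\pi}\,m\vol(m))^{-1}$. From $m\vol(m)\int_0^\infty t^k\mathrm e^{-t^2/2}\ud t=(2\pi)^{m/2}$, we obtain, for $T\in\mathbf G(n,m)$ and $w,e\in\R^n$,
\begin{align*}
\textstyle\int_{T^\perp}((w\bullet g)^+)^k\gamma_n(g)\ud g&=M_0|T^\perp_\natural w|^k,\\
\textstyle\int_{T^\perp}(e\bullet g)^2((w\bullet g)^+)^k\gamma_n(g)\ud g&\le m|T^\perp_\natural e|^2M_0|T^\perp_\natural w|^k .
\end{align*}
For the inequality, split $T^\perp_\natural e$ into its parts parallel and orthogonal to $T^\perp_\natural w$. Their squared lengths contribute with the factors $k+1=m$ and $1$, and the mixed term vanishes.
\end{remark}

\begin{theorem}\label{thm:width}
Suppose $X$ is connected. Then $m^k\vol(m)\mathbf w(X)\le\int|h|^k\ud\|V\|$, with equality for round spheres of density $1$.
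\end{theorem}
\begin{proof}
Let $A=\gamma_n\mathbf 1$. For $f$ as in \ref{def:field}\eqref{it:identity}, partial integration and Euler's identity give
\[
\textstyle\int A\bullet D^2f\ud\mathscr L^n=\int\gamma_n(g)\,g\bullet\nabla f(g)\ud g=\int f\gamma_n\ud\mathscr L^n .
\]
By \ref{lem:garding} and \ref{rem:gauss}, $A$ has cost $m^{2-m}M_0$. The inequality follows from \ref{thm:test}. For the unit sphere of dimension $m$, we have $\mathbf w=(m+1)\vol(m+1)/\vol(m)$ and $|h|=m$.
\end{proof}

\section{Hypersurfaces of revolution}\label{sec:revolution}

\begin{example}\label{ex:spindle}
Suppose $0<\theta_0<\pi/2$ and $\lambda$ is a positive, even, continuous function on $[-\theta_0,\theta_0]$. Define
\[
r(\theta)=\exp\Big(-\int_0^\theta\frac{\tan t}{k\lambda(t)}\ud t\Big),\qquad z(\theta)=\int_0^\theta\frac{r(t)}{k\lambda(t)}\ud t,
\]
so that $r'=-z'\tan\theta$. Rotate the curve $(z,r)$ about the $z$ axis in $\R^{m+1}$, and close both ends by the tangent cones. The resulting convex spindle has an axis of length
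\[
\ell=2z(\theta_0)+2r(\theta_0)\cot\theta_0 .
\]
Its principal curvatures are $r^{-1}\cos\theta$, taken $k$ times, and $k\lambda r^{-1}\cos\theta$; on the cones, the last one is $0$. Hence the integral of the $k$-th power of its mean curvature equals $Z(m)E$, where
\[
E=\int_{-\theta_0}^{\theta_0}(1+\lambda)^k\cos^{k-1}\theta\;z'\ud\theta+2r(\theta_0)\cot\theta_0\cos^{k-1}\theta_0 .
\]
Replacing the tips by tangent spherical caps of radius $\varepsilon$ changes $E$ and $\ell$ by $O(\varepsilon)$ and gives a hypersurface of class $C^{1,1}$. Mollifying its gauge function gives smooth convex hypersurfaces of revolution whose curvatures converge boundedly almost everywhere. Therefore
\[
\Gamma(m)\le Z(m)E/\ell .
\]
\end{example}

\begin{lemma}\label{lem:upper}
We have $\Gamma(m)\le Z(m)$, with strict inequality for $m\ge5$, and
\[
\Gamma(m)/Z(m)\le(1+o(1))\,\mathrm e\sqrt{\pi\log m}/m\quad\text{as $m\to\infty$}.
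\]
\end{lemma}
\begin{proof}
Let $I(p)=\int_{-\pi/2}^{\pi/2}\cos^p\theta\ud\theta$. For $\lambda=1/k$, we have $r=z'=\cos\theta$ and $\ell=2/\sin\theta_0$, hence
\[
E/\ell\le\tfrac12\mathrm e\,I(k)\sin\theta_0+\cos^{k-1}\theta_0 .
\]
Letting $\theta_0\to0$ gives $\Gamma(m)\le Z(m)$. Choosing instead $\cos^{k-1}\theta_0=1/k$ gives the asymptotic bound, since then $\sin\theta_0$ is asymptotic to $(2k^{-1}\log k)^{1/2}$ and $I(k)$ to $(2\pi/k)^{1/2}$.

For $\lambda=1/(kp)$, we have $r=\cos^p\theta$ and $z'=p\cos^p\theta$. As $\theta_0\to\pi/2$, the quotient $E/\ell$ tends to
\[
\Big(1+\frac1{kp}\Big)^k\frac{I(p+k-1)}{I(p)}=1+\frac{3-k}{2p}+o(1/p)\quad\text{as $p\to\infty$}.
\]
If $k\ge4$, this is less than $1$ for large $p$.
\end{proof}

The next lemma rests on an alternative: a solution of a differential equation yields either a test field or a good spindle.

\begin{lemma}\label{lem:ode}
Suppose $m\ge3$ and $0<C<\Gamma(m)/Z(m)$. Then there exist $0<\theta_1<\pi/2$ and, on $[-\theta_1,\theta_1]$, an odd function $B$ of class $1$ and an even continuous function $\lambda$ such that $0<\lambda\le1/(k-1)$, $B(\theta_1)\tan\theta_1=C$, and
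\begin{equation}\label{eq:ode}
B'=\big((1+\lambda)\cos\theta\big)^{k-1},\qquad C-B\tan\theta=\big(1-(k-1)\lambda\big)B' .
\end{equation}
\end{lemma}
\begin{proof}
The function $\lambda\mapsto(1+\lambda)^{k-1}(1-(k-1)\lambda)$ has derivative $-k(k-1)\lambda(1+\lambda)^{k-2}$ and maps $[0,1/(k-1)]$ onto $[0,1]$. Its inverse $\Psi$ is continuous, and smooth on $(0,1)$. We solve
\[
B'=\big((1+\Psi(y))\cos\theta\big)^{k-1},\qquad y=\frac{C-B\tan\theta}{\cos^{k-1}\theta},\qquad B(0)=0
\]
on the maximal interval $[0,\theta_1)$ on which $0<y<1$; note that $y(0)=C<1$ by \ref{lem:upper}. Since $B$ increases and $B\tan\theta<C$, we have $\theta_1<\pi/2$. Thus $y$ tends to $0$ or to $1$ at $\theta_1$. We put $\lambda=\Psi(y)$ and extend $B$ and $\lambda$ by reflection, so that \eqref{eq:ode} holds. If $y$ tends to $0$, the lemma is proved.

Suppose $y$ tends to $1$, and apply \ref{ex:spindle} with this $\lambda$ and $\theta_0<\theta_1$. By \eqref{eq:ode},
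\[
Cz'+(rB)'=(C-B\tan\theta+k\lambda B')z'=(1+\lambda)^k\cos^{k-1}\theta\;z' .
\]
Integration gives
\[
E=C\ell+2r(\theta_0)\cot\theta_0\cos^{k-1}\theta_0\,(1-y(\theta_0))\le(C+1-y(\theta_0))\ell .
\]
Letting $\theta_0\to\theta_1$, we get $\Gamma(m)\le CZ(m)$, a contradiction.
\end{proof}

\section{Diameter bounds}\label{sec:diameter}

We fix a unit vector $e$ and write $g=se+g'$, or $g=(s,g')$, with $g'\in e^\perp$. Two identities will be used.

\begin{remark}\label{rem:identities}
Suppose $a,b\ge0$ are bounded Borel functions on $\R$ which decay rapidly, and
\begin{equation}\label{eq:field}
A(g)=\gamma_{n-1}(g')\big(a(s)\,e\otimes e+b(s)(\mathbf 1-e\otimes e)\big).
\end{equation}
For $f$ as in \ref{def:field}\eqref{it:identity}, let $\varphi(s)=\int f(s,g')\gamma_{n-1}(g')\ud g'$. This function is of class $2$, with bounded derivatives, because $|D^2f(g)|\le C|g'|^{-1}$ and $n\ge3$. Partial integration in $g'$ and Euler's identity give
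\begin{equation}\label{eq:reduce}
\textstyle\int A\bullet D^2f\ud\mathscr L^n=\int\big(a\varphi''+b(\varphi-s\varphi')\big)\ud s .
\end{equation}

Next, if $\beta$ is odd and of class $1$ on $[-\tau,\tau]$ and $\varphi$ is of class $2$, then
\begin{equation}\label{eq:parts}
\int_{-\tau}^\tau\big((\tau\beta(\tau)-s\beta)\varphi''+\beta'(\varphi-s\varphi')\big)\ud s=\beta(\tau)\big(\varphi(\tau)+\varphi(-\tau)\big),
\end{equation}
since the integrand is the derivative of $(\tau\beta(\tau)-s\beta)\varphi'+\beta\varphi$.
\end{remark}

\begin{theorem}\label{thm:main}
Suppose $X$ is connected, $d=\diam X$, and $\mathcal E=\int|h|^{m-1}\ud\|V\|$. Then the following three statements hold.
\begin{enumerate}
\item\label{it:low} If $m\le4$, then $\mathcal E\ge Z(m)d$.
\item\label{it:hyper} If $n=m+1$, then $\mathcal E\ge\Gamma(m)d$.
\item\label{it:large} $\mathcal E\ge(1-\delta_m)\,\mathrm e\sqrt{\pi\log m}\;m^{-1}Z(m)d$, where $\delta_m$ depends only on $m$ and tends to $0$ as $m\to\infty$.
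\end{enumerate}
Together with \ref{lem:upper}, these statements imply Theorem A.
\end{theorem}
\begin{proof}
After a rigid motion, we may assume $0,de\in X$, so that $H_X(g)\ge ds^+$. In each case we construct a test field and apply \ref{thm:test}.

\smallskip
\emph{Proof of \eqref{it:low}.}
The case $m=2$ is contained in \ref{thm:width}. Otherwise, we use \eqref{eq:field} with $a=kb$ and
\[
b=\gamma_1\ \text{ if $m=3$},\qquad b=(1+s^2/6)\gamma_1\ \text{ if $m=4$}.
\]
The right side of \eqref{eq:reduce} equals $\int\varrho\varphi\ud s$, where $\varrho=kb''+sb'+2b$. We compute
\[
\varrho=s^2\gamma_1\ \text{ if $m=3$},\qquad\varrho=(s^2/6+s^4/3)\gamma_1\ \text{ if $m=4$}.
\]
Thus \ref{def:field}\eqref{it:identity} holds for the measure $\nu$ with density $\varrho(s)\gamma_{n-1}(g')\ge0$, and
\[
\textstyle\int H_X\ud\nu\ge d\int_0^\infty s\varrho\ud s=d\,k\,b(0)=dk/\sqrt{2\pi}.
\]
Let $T\in\mathbf G(n,m)$ and $t=|T_\natural^\perp e|^2$. The eigenvalues of $(\mathbf 1+(k-1)e\otimes e)_T$ are $k-(k-1)t,1,\dots,1$. By \ref{lem:garding}, the value of $\cc$ at this endomorphism is at most $(k+t)^{1-k}$. By \ref{rem:gauss}, the integral in \ref{def:field}\eqref{it:cost} is therefore at most $M_0|w|^k$ times
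\[
(2+t)^{-1}\le\tfrac12\ \text{ if $m=3$},\qquad(3+t)^{-2}(1+\tfrac23t)\le\tfrac19\ \text{ if $m=4$}.
\]
So $A$ has cost $k^{1-k}M_0$, and \ref{thm:test} gives $\mathcal E\ge k^km\vol(m)d=Z(m)d$.

\smallskip
\emph{Proof of \eqref{it:hyper}.}
By \eqref{it:low} and \ref{lem:upper}, we may assume $m\ge3$. Let $C$, $\theta_1$, $B$, and $\lambda$ be as in \ref{lem:ode}. Put $\tau=\tan\theta_1$ and $\beta(\sigma)=B(\arctan\sigma)$, so that $\tau\beta(\tau)=C$. For $\sigma=\tan\theta\in[-\tau,\tau]$, let
\[
a(\sigma)=C-\sigma\beta(\sigma)=(1-(k-1)\lambda)B'(\theta),\qquad b(\sigma)=k^{-1}\beta'(\sigma)=k^{-1}B'(\theta)\cos^2\theta .
\]
For other $\sigma$, let $a=b=0$. Both functions are nonnegative. Choose a continuous $\rho\ge0$ with compact support in $(0,\infty)$ and $\int\rho(t)t^k\ud t=1$. For $t>0$ and $\omega$ in the unit sphere $\Sp'$ of $e^\perp$, define
\[
A(t\sigma,t\omega)=\rho(t)\big(a(\sigma)\,e\otimes e+b(\sigma)(\mathbf 1-e\otimes e-\omega\otimes\omega)\big),
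\]
and let $A=0$ on the axis $\R e$.

For $f$ as in \ref{def:field}\eqref{it:identity}, let $\varphi(\sigma)=\int_{\Sp'}f(\sigma,\omega)\ud\omega$. At $(\sigma,\omega)$, Euler's identity shows that $(\mathbf 1-e\otimes e-\omega\otimes\omega)\bullet D^2f$ equals the Laplacian of $f(\sigma,\cdot)$ on $\Sp'$ plus $k(f-\sigma\partial_sf)$. As $\ud g=t^{k+1}\ud t\ud\sigma\ud\omega$, we obtain from \eqref{eq:parts} that
\[
\textstyle\int A\bullet D^2f\ud\mathscr L^n=\int\big(a\varphi''+kb(\varphi-\sigma\varphi')\big)\ud\sigma=\beta(\tau)\big(\varphi(\tau)+\varphi(-\tau)\big).
\]
The right side defines a measure $\nu$ with
\[
\textstyle\int H_X\ud\nu\ge d\,\tau\beta(\tau)\,m\vol(m)=Cm\vol(m)d .
\]

It remains to bound the cost. The set $T^\perp$ is now a line, and at most one of its halves contributes. We may assume that this half consists of the points $g=t(\sigma,\omega)$ with $t>0$ and $\sigma=\tan\theta\in[-\tau,\tau]$, since otherwise the integrand vanishes. Then $|g|=t/\cos\theta$, and $A(g)_T$ has the eigenvalues
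\[
\rho(t)B'(\theta)\cos^2\theta\cdot\big(1-(k-1)\lambda,\ k^{-1},\dots,k^{-1}\big).
\]
By \ref{lem:garding} and \eqref{eq:ode},
\[
\cc(A(g)_T)\le\rho(t)B'(\theta)\cos^2\theta\;k^{-k}(1+\lambda)^{1-k}=k^{-k}\rho(t)\cos^{k+1}\theta .
\]
Integrating along the half line, we see that $A$ has cost $k^{-k}$. Hence $\mathcal E\ge CZ(m)d$ by \ref{thm:test}, and we let $C\to\Gamma(m)/Z(m)$.

\smallskip
\emph{Proof of \eqref{it:large}.}
We may assume that $m$ is large. Let $\tau=(2\log k-2\log\log k)^{1/2}$ and $\beta(s)=\int_0^s\gamma_1$. We use \eqref{eq:field} with
\[
a(s)=\tau\beta(\tau)-s\beta(s),\qquad b(s)=\gamma_1(s)\qquad\text{for $|s|\le\tau$},
\]
and $a=b=0$ elsewhere. By \eqref{eq:reduce} and \eqref{eq:parts}, \ref{def:field}\eqref{it:identity} holds for a measure $\nu$ with $\int H_X\ud\nu\ge d\tau\beta(\tau)$. For $|s|\le\tau$, we have
\[
0\le a/b\le a_m,\qquad\text{where }a_m=\frac{\tau}{2\gamma_1(\tau)}=\frac{\sqrt{\pi/2}\,\tau k}{\log k}=o(k).
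\]
Thus, for such $s$, one eigenvalue of $A(g)_T/\gamma_n(g)$ lies in $[0,a_m]$ and the others equal $1$. By \ref{lem:garding} and \ref{rem:gauss}, $A$ has cost
\[
\Big(\frac{k-1}{k^2-a_m}\Big)^{k-1}M_0=(1+o(1))\,m^{2-m}M_0 .
\]
Since $\tau\beta(\tau)=(1+o(1))(\tfrac12\log m)^{1/2}$, \ref{thm:test} gives
\[
\mathcal E\ge(1-o(1))\sqrt{\pi\log m}\;m^k\vol(m)d .
\]
Finally, $m^k\vol(m)=(1+1/k)^kZ(m)/m$.

\smallskip
Applying \eqref{it:low} and \eqref{it:large} to convex hypersurfaces of revolution gives lower bounds for $\Gamma(m)$ which match \ref{lem:upper}. This yields the remaining assertions of Theorem A.
\end{proof}

\begin{remark}\label{rem:threshold}
Suppose $m\ge3$ and $0<C<1$, and let $y$ be as in the proof of \ref{lem:ode}. If $y$ first reaches $0$, the proof of \ref{thm:main}\eqref{it:hyper} gives $\Gamma(m)\ge CZ(m)$. If $y$ first reaches $1$, the proof of \ref{lem:ode} gives $\Gamma(m)\le CZ(m)$. Hence $\Gamma(m)/Z(m)$ is the supremum of those $C$ for which $y$ first reaches $0$.
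\end{remark}

\begin{corollary}\label{cor:decomposition}
Suppose $V$ is integral and $(\Pi,\upsilon)$ is a decomposition of $V$ with respect to $\mathbf{IV}_m(\R^n)$ in the sense of \cite[4.7]{Cho22}; such a decomposition exists by \cite[4.11]{Cho22}. Then
\[
m^{m-1}\vol(m)\sum_{W\in\Pi}\upsilon(W)\,\mathbf w(\spt\|W\|)\le\int|h|^{m-1}\ud\|V\| .
\]
If $m\le4$ or $n=m+1$, then also
\[
\Gamma(m)\sum_{W\in\Pi}\upsilon(W)\diam\spt\|W\|\le\int|h|^{m-1}\ud\|V\| .
\]
\end{corollary}
\begin{proof}
By definition, the members of $\Pi$ are nonzero integrally indecomposable integral varifolds, and the positive integers $\upsilon(W)$ satisfy $V=\sum\upsilon(W)W$ and $\|\updelta V\|=\sum\upsilon(W)\|\updelta W\|$. Two integral varifolds of locally bounded first variation have the same mean curvature almost everywhere on the set where both have positive density (see \cite[3.6]{Cho22}, which rests on \cite[4.8]{Men13}). Hence $\mathbf h(W,\cdot)=h$ holds $\|W\|$ almost everywhere. It follows that
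\[
\textstyle\sum\upsilon(W)\int|\mathbf h(W,\cdot)|\ud\|W\|=\|\updelta V\|(\R^n)=\sum\upsilon(W)\|\updelta W\|(\R^n),
\]
so no $\|\updelta W\|$ has a singular part with respect to $\|W\|$. Thus each $W$ satisfies the general hypothesis. Its support is connected, since restriction to a proper nonempty relatively open and closed subset would decompose $W$. We apply \ref{thm:width} and Theorem A to each $W$ and sum.
\end{proof}

\begin{remark}
The bounds of \cite{MS17} are not sharp, but they concern the geodesic diameter and require only $h\in\mathbf L_{m-1}(\|V\|,\R^n)$. We have not obtained sharp constants in that generality. Here the summability of $|h|^m$ is used in Section \ref{sec:projection} and for the error terms in \ref{thm:test}; it does not enter the constants.
\end{remark}

\end{document}
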